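\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Hydrodynamic instability in the point vortex model: the time of validity of the mean-field limit and non-equilibrium fluctuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We consider $N$ point vortices on the torus, with the exact Biot--Savart interaction, sampled independently from an arbitrary smooth positive steady solution of the Euler equation.
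We prove that the mean-field approximation fails in a time of order $\log N$ if and only if the steady solution is linearly unstable.
If the linear growth rate is $\lambda>0$, the failure occurs at time $(\log N)/(2\lambda)$, up to a bounded random error and an explicit $\log\log N$ term due to Jordan blocks.
Before this critical time the fluctuations are Gaussian.
At the critical time molecular chaos is lost and, for shear flows, we identify the random solution of the Euler equation that the vortices follow.
\end{abstract}

\section{Introduction}

We study the point vortex model on $\T=\R^2/\mathbb Z^2$. It consists of $N$ identical vortices that move according to
\begin{equation}\label{pv}
\dot x_i=\frac1N\sum_{j\ne i}K(x_i-x_j),\qquad i=1,\dots,N,
\end{equation}
where $K$ is the Biot--Savart kernel. There is no noise and no cut-off.
If the initial positions are independent with a smooth positive density, the empirical measure converges, on bounded time intervals, to the solution of the Euler equation
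\begin{equation}\label{euler}
\partial_t\omega+(K*\omega)\cdot\nabla\omega=0;
\end{equation}
see \cite{Sch96,JW18,Ser20,Ros22}.
Around a steady solution $\rho$, the quantitative versions of this result bound the error by roughly $N^{-1/2}e^{Ct}$, with $C$ given by norms of $\rho$.
They reach a small multiple of $\log N$, and leave open whether the approximation really fails on that scale.

This article has two aims:
\begin{enumerate}
\item to decide for which $\rho$ the vortices leave the steady solution in logarithmic time, and to compute that time;
\item to describe the system up to the moment at which it leaves, and at that moment.
\end{enumerate}

The first question is answered, for every smooth positive $\rho$, in Theorem \ref{exit}.
The answer depends only on the linearized Euler equation.
Neither the close encounters between vortices nor the separation of trajectories at hyperbolic stagnation points shortens the time.

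For the second question we distinguish two regimes.
While the deviation from $\rho$ is infinitesimal, it is Gaussian and carried by the fastest modes (Theorem \ref{gauss}).
When it becomes of order one, two given vortices are no longer independent (Corollary \ref{chaos}), and the empirical measure follows a random solution of \eqref{euler} that issues from $\rho$ at time $-\infty$ (Theorem \ref{critical}).
We identify the law of this solution for shear flows only.

The closest earlier work is that of Han-Kwan and Nguyen \cite{HN16}. They treat Newtonian particles with smooth or one-dimensional Coulomb forces, and show that suitably chosen configurations leave an unstable Vlasov equilibrium in a time $O(\log N)$.
For the Euler equation itself, nonlinear instability is proved in \cite{FSV97,Gre00,BGS02,Lin04}, and unstable manifolds are constructed in \cite{LZ13}. These results concern perturbations that are functions, and do not apply to a sum of Dirac masses.
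Gaussian fluctuations at fixed times are obtained in \cite{WZZ23} for vortices with noise.

The proofs rest on Liouville's theorem, which expresses the density of the system through one linear statistic. This statistic controls the other fluctuations along each trajectory. It is a pathwise version of the relative entropy of Jabin and Wang \cite{JW18}.
The main point is that the singular part of the interaction makes it grow at an arbitrarily small exponential rate, so that its growth is driven by finitely many smooth observables. These are then compared with the linearized evolution over time steps of fixed length.
The idea of controlling a strong quantity by a weak one comes from \cite{GS95,BGS02}. Comparison with the linearized evolution on logarithmic time scales has been used for stochastic spin systems in \cite{DPV86,CS17}.

\section{Definitions and statement of the results}

Let $-\Delta G=\delta_0-1$ on $\T$ and $K=(\partial_2G,-\partial_1G)$. The kernel $K$ is odd, divergence free and smooth away from the origin, and $|K(x)|\le C/|x|$.
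The energy $\sum_{i\neq j}G(x_i-x_j)$ is conserved by \eqref{pv}, so vortices that start at distinct points never collide. The dynamics is thus global, and it preserves the Lebesgue measure on $\T^N$.

We fix a probability density $\rho\in C^\infty(\T)$ such that
\[
\rho>0,\qquad u\cdot\nabla\rho=0,\qquad u:=K*\rho .
\]
Every smooth steady flow with zero mean velocity fits this setting after a change of the time unit: if $\bar\omega$ is its vorticity, take $\rho=1+c\bar\omega$ with $c>0$ small.
We call $\rho$ a \emph{shear flow} if it depends only on the second coordinate.

The initial positions $x_1(0),\dots,x_N(0)$ are independent with law $\rho$. We write
\[
\mu_t=\frac1N\sum_{i=1}^N\delta_{x_i(t)},\qquad \nu_t=\mu_t-\rho,\qquad \ip{\nu,\varphi}=\int\varphi\,d\nu,
\]
and denote by $d_1$ the Wasserstein distance of order one. Test functions are real, except when we speak of eigenfunctions.
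The field $\sqrt N\nu_0$ converges in finite-dimensional distributions to the centered Gaussian field $\cW$ with $\operatorname{Var}\cW(\varphi)=\operatorname{Var}_\rho\varphi$.

For $\varphi\in C^2(\T)$ let
\[
H_\varphi(x,y)=\tfrac12K(x-y)\cdot\big(\nabla\varphi(x)-\nabla\varphi(y)\big)\quad(x\ne y),\qquad H_\varphi(x,x)=0 .
\]
This kernel is symmetric and continuous off the diagonal, and $|H_\varphi|\le C\|\varphi\|_{C^2}$.
As in \cite{Sch96}, a weakly continuous path of probability densities is a \emph{weak solution} of \eqref{euler} if, for all $\varphi\in C^2$ and $s<t$,
\begin{equation}\label{weak}
\ip{\omega_t-\omega_s,\varphi}=\int_s^t\iint H_\varphi\,d\omega_r\,d\omega_r\,dr .
\end{equation}

\subsection{Linear stability of the Euler equation}

The linearization of \eqref{euler} at $\rho$ and its adjoint are
\[
\cL f=-u\cdot\nabla f-(K*f)\cdot\nabla\rho,\qquad
\cA\varphi=u\cdot\nabla\varphi-K*(\rho\nabla\varphi)=u\cdot\nabla\varphi+K*(\varphi\nabla\rho).
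\]
Here the convolution of two vector fields includes their scalar product. We put $U_t=e^{t\cA}$.

\begin{definition}
The growth rate of $\rho$ is $\lambda=\lim_{t\to\infty}t^{-1}\log\|e^{t\cL}\|_{L^2\to L^2}\ge0$. We call $\rho$ linearly unstable if $\lambda>0$.
\end{definition}

The Kolmogorov flows $\rho(x)=1+\frac12\cos(2\pi mx_2)$, $m\ge2$, are classical unstable examples \cite{FSV97,Lin03}.
The next proposition collects standard facts (compare \cite{BGS02}); we include its proof.

\begin{proposition}\label{linear}
The operators $U_t$ are bounded on $L^2$, on $C^k$ $(k\ge0)$ and on $C^\alpha$ $(0<\alpha\le\frac12)$, locally uniformly in $t$.
For every $b>0$ outside a countable set there are $\alpha\in(0,\frac12]$ and a real projection $\Pi$ of finite rank, commuting with $U_t$, with the following properties.
\begin{enumerate}
\item[(i)] The range $E$ of $\Pi$ is the sum of the generalized eigenspaces of $\cA$ for the eigenvalues of real part larger than $b$, and $E\subset C^\alpha$.
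\item[(ii)] $\|U_t(1-\Pi)\|\le Ce^{bt}$ for $t\ge0$, on $L^2$ and on $C^\alpha$.
\item[(iii)] If $\rho$ is a shear flow, then (ii) also holds on $C^2$. In that case the elements of $E$ are smooth, as are the eigenfunctions of $\cL$ whose eigenvalue has positive real part.
\end{enumerate}
\end{proposition}

If $\lambda=0$, then $\Pi=0$. If $\lambda>0$, we always take $b<\lambda/4$, and $\lambda$ is the largest real part of an eigenvalue.
In this case let $\Pi_\lambda$ be the spectral projection for the eigenvalues of real part $\lambda$. On its range, write the Jordan decomposition $\cA=\lambda+J+\mathcal N$, where $J$ is semisimple with imaginary spectrum and $\mathcal N$ is nilpotent. Let $p\ge0$ be the largest integer with $\mathcal N^p\neq0$, and set
\[
g(t)=(1+t)^pe^{\lambda t},\qquad V_t=\frac1{p!}\,\mathcal N^pe^{tJ}\Pi_\lambda .
\]
The operators $V_t$ form a bounded family with values in $E$. They do not depend on $t$ if the leading eigenvalues are real. For $t\ge0$,
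\begin{equation}\label{asym}
U_t\Pi=g(t)\Big(V_t+O\big(\tfrac1{1+t}\big)\Big).
\end{equation}

\subsection{Instability at the level of the vortices: exit time and fluctuations}

The initial deviation has size $N^{-1/2}$, and the linear evolution multiplies it by $g(t)$. For $\lambda>0$ we therefore define the \emph{critical time} $t_N$ by $g(t_N)=\sqrt N$, so that
\[
t_N=\frac{\log N}{2\lambda}-\frac p\lambda\log\log N+O(1).
\]
We compare it with the exit time $T_\delta=\inf\{t\ge0:d_1(\mu_t,\rho)\ge\delta\}$.

\begin{theorem}\label{exit}
\begin{enumerate}
\item[(i)] Let $\lambda=0$. For every $\delta>0$, $T_\delta/\log N\to\infty$ in probability. Moreover, for all $A,\varepsilon>0$ and $\varphi\in C^\infty$,
\[
\PP\Big(\sup_{0\le t\le A\log N}|\ip{\nu_t,\varphi}|>N^{-1/2+\varepsilon}\Big)\longrightarrow0 .
\]
\item[(ii)] Let $\lambda>0$. There is $\delta_0>0$, depending only on $\rho$, such that for every $\delta\in(0,\delta_0]$,
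\[
\lim_{L\to\infty}\ \limsup_{N\to\infty}\ \PP\big(|T_\delta-t_N|>L\big)=0 .
\]
\end{enumerate}
\end{theorem}

No relation is assumed between $\lambda$ and the Lyapunov exponent of the velocity field $u$.
In the remaining statements $\lambda>0$.

\begin{theorem}\label{gauss}
Let $s_N$ satisfy $\liminf s_N/t_N>0$ and $t_N-s_N\to\infty$. For every $\varphi\in C^\infty$,
\[
\frac{\sqrt N}{g(s_N)}\ip{\nu_{s_N},\varphi}-\sqrt N\ip{\nu_0,V_{s_N}\varphi}\longrightarrow0
\]
in probability. In particular, along any subsequence on which $V_{s_N}\to V$, the first term converges in distribution to $\cW(V\varphi)$.
\end{theorem}

The next corollary shows that, at the critical time, no other deterministic profile can take the place of $\rho$.

\begin{corollary}\label{chaos}
If $s_N\ge0$ and $t_N-s_N\to\infty$, the law of $(x_1(s_N),x_2(s_N))$ converges to $\rho\otimes\rho$.
For every sufficiently large fixed $L$, the $d_1$-distance between the law of $(x_1(t_N-L),x_2(t_N-L))$ and the product of its marginals has a positive lower limit.
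\end{corollary}

Let $\cZ$ be the real span of the real and imaginary parts of the eigenfunctions of $\cL$ whose eigenvalue has real part $\lambda$.

\begin{theorem}\label{critical}
\begin{enumerate}
\item[(i)] The processes $(\mu_{t_N+s})_{s\in\R}$ are tight for locally uniform convergence in $d_1$. Every limit point is almost surely a weak solution of \eqref{euler} with $\|\omega_s-\rho\|_{L^1}=O(e^{\lambda s})$ as $s\to-\infty$.
\item[(ii)] Let $\rho$ be a shear flow. For each $\zeta\in\cZ$ there is a unique solution $\omega^\zeta\in C(\R;C^2)$ of \eqref{euler} such that
\begin{equation}\label{ancient}
\|\omega^\zeta_s-\rho\|_{C^2}=O(e^{\lambda s}),\qquad \|\omega^\zeta_s-\rho-e^{s\cL}\zeta\|_{L^2}=O(e^{2\lambda s})\qquad(s\to-\infty).
\end{equation}
Along any subsequence on which $V_{t_N}\to V$, the process $(\mu_{t_N+s})_{s\in\R}$ converges in distribution to $\omega^\zeta$, where $\zeta$ is the Gaussian element of $\cZ$ defined by $\ip{\zeta,\varphi}=\cW(V\varphi)$.
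\end{enumerate}
\end{theorem}

When there is a single pair of fastest modes, the pattern that forms is deterministic, and only its position and its time of appearance are random.

\begin{corollary}\label{gumbel}
Let $\rho$ be a shear flow whose eigenvalues of real part $\lambda$ have total algebraic multiplicity two. There is a deterministic non-steady solution $\omega^*$ of \eqref{euler} such that $(\mu_{t_N+s})_{s\in\R}$ converges in distribution to
\[
\omega^*_{s-\Gamma/(2\lambda)}\big(\,\cdot+(\Theta,0)\big),
\]
where $\Gamma$ is a standard Gumbel variable and $\Theta$ is an independent uniform variable on $[0,1)$.
\end{corollary}

\section{Proofs}

We fix $b$, $\alpha$ and $\Pi$ as in Proposition \ref{linear}, and put $\kappa=\alpha/(2+\alpha)\le\frac15$. Constants may depend on these objects, on $\rho$ and on fixed test functions, but not on $N$ or on time. We write w.h.p.\ for ``with probability tending to one''. All estimates on the vortex system concern times in $[0,(\log N)^2]$.

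\subsection{Proof of Theorem \ref{exit}}

Since $K$ is odd, $\mu_t$ satisfies \eqref{weak}. For a bounded kernel $H$ let $Q_t(H)=\iint H\,d\nu_t\,d\nu_t$.
We have $2\int H_\varphi(x,y)\rho(y)\,dy=\cA\varphi(x)$ and $\iint H_\varphi\,d\rho\,d\rho=0$. Hence
$\frac d{dt}\ip{\nu_t,\varphi}=\ip{\nu_t,\cA\varphi}+Q_t(H_\varphi)$ and, for smooth $\varphi$,
\begin{equation}\label{duhamel}
\ip{\nu_{t+s},\varphi}-\ip{\nu_t,U_s\varphi}=\int_t^{t+s}Q_r\big(H_{U_{t+s-r}\varphi}\big)\,dr .
\end{equation}
The statistic that governs the proof is
\[
S_t=\sum_{i=1}^N\big(\log\rho(x_i(0))-\log\rho(x_i(t))\big).
\]
It has two properties. First, $\cA\log\rho=u\cdot\nabla\log\rho-K*\nabla\rho=0$, so its evolution has no linear term:
\begin{equation}\label{Sdot}
S_t=-N\int_0^tQ_r(H_{\log\rho})\,dr .
\end{equation}
Second, $e^{-S_t}\prod_i\rho(x_i(0))=\prod_i\rho(x_i(t))$. As the Lebesgue measure is preserved, for every measurable $F\ge0$ on $\T^N$,
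\begin{equation}\label{liouville}
\EE\big[F(x(t))\,e^{-S_t}\big]=\EE\big[F(x(0))\big].
\end{equation}
We measure the size of the fluctuations by
\[
Y(t)=N^{-1/2}\Big((\log N)^2+\max_{0\le r\le t}S_r\Big)^{1/2}.
\]
This process is continuous, nondecreasing and bounded by a constant, and $Y(0)=N^{-1/2}\log N$.

We also need to isolate the singularity of $H_{\log\rho}$. Multiply this kernel by a continuous symmetric cut-off with values in $[0,1]$ that vanishes near the diagonal, and approximate the product uniformly by a symmetric trigonometric polynomial. For every $\sigma>0$ we obtain
\begin{equation}\label{split}
H_{\log\rho}=H'+\sum_{j,k=1}^nc_{jk}\,e_j\otimes e_k,\qquad |H'|\le M_0,\qquad \sup_y\|H'(\cdot,y)\|_{L^2(\rho)}\le\sigma .
\end{equation}
Here $H'$ is symmetric, the $e_j$ are smooth with $\|e_j\|_\infty=1$, and $M_0=\|H_{\log\rho}\|_\infty+1$ does not depend on $\sigma$.
We choose $\sigma$ so small that $H'/b$ satisfies the hypothesis of Lemma \ref{moment}(ii) in the Appendix, and put $m(t)=\max_j|\ip{\nu_t,e_j}|$.

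The proof has three steps. We first derive inequalities valid along trajectories. We then bound $Y$ by the unstable part of $\nu$, and finally compare that part with its linear evolution.

\subsubsection*{Step 1}

\begin{proposition}\label{path}
Let $\psi\in C^\alpha$ and $\tau>0$. W.h.p., for all $t$ and all $s\in[0,\tau]$,
\begin{align}
|\ip{\nu_t,\psi}|&\le3\|\psi\|_\infty Y(t),\label{P1}\\
|\ip{\nu_{t+s},\psi}-\ip{\nu_t,U_s\psi}|&\le C_{\psi,\tau}\,Y(t+s)^{1+\kappa},\label{P2}\\
Y(t)^2&\le2e^{bt}Y(0)^2+C\int_0^te^{b(t-r)}m(r)^2\,dr .\label{P3}
\end{align}
\end{proposition}

\begin{proof}
Fix $t$ and $s>0$. For a bounded function $f$, Lemma \ref{moment}(i), \eqref{liouville} and Markov's inequality give
\begin{equation}\label{one}
|\ip{\nu_t,f}|\le2\|f\|_\infty Y(t),
\end{equation}
except with probability $2e^{-(\log N)^2}$.
Next let $(H_r)$ be a deterministic measurable family of kernels that satisfy the hypothesis of Lemma \ref{moment}(ii) with a common $M$. By Jensen's inequality and \eqref{liouville},
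\[
\EE\exp\Big(\frac1s\int_t^{t+s}\big(N|Q_r(H_r)|-S_r\big)\,dr\Big)\le6e^{4M}.
\]
Therefore, except with probability $6e^{4M}e^{-(\log N)^2}$,
\begin{equation}\label{two}
\int_t^{t+s}|Q_r(H_r)|\,dr\le\int_t^{t+s}Y(r)^2\,dr .
\end{equation}
We may thus use polynomially many instances of \eqref{one} and \eqref{two} at once. We first take $t$ and $s$ in a grid of mesh $N^{-2/\kappa}$.

Let $\psi_\eta$ be a mollification of $\psi$, with $\|\psi-\psi_\eta\|_\infty\le C\eta^\alpha$ and $\|\psi_\eta\|_{C^2}\le C\eta^{-2}$.
Apply \eqref{one} to $\psi-\psi_\eta$ at time $t+s$ and to $U_s(\psi-\psi_\eta)$ at time $t$. Apply \eqref{duhamel} to $\psi_\eta$, and \eqref{two} to the kernels in \eqref{duhamel} multiplied by $c\eta^2$, with $c$ small. For every dyadic $\eta\in[1/N,1]$, the left side of \eqref{P2} is then at most
\[
C_{\psi,\tau}\big(\eta^\alpha Y(t+s)+\eta^{-2}Y(t+s)^2\big).
\]
Taking $\eta$ comparable to $Y(t+s)^{1/(2+\alpha)}$ proves \eqref{P2} on the grid.

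By \eqref{weak} and the same mollification,
\begin{equation}\label{holder}
|\ip{\nu_t-\nu_{t'},f}|\le C\|f\|_{C^\alpha}|t-t'|^\kappa\qquad(|t-t'|\le1).
\end{equation}
Also $\|U_s\psi-U_{s'}\psi\|_\infty\le C|s-s'|^\alpha$ for $s,s'\in[0,\tau]$, by \eqref{mild} below. Rounding times down to the grid therefore costs $O(N^{-2})$. This gives \eqref{P1} and \eqref{P2} for all times.

Finally, insert \eqref{split} into \eqref{Sdot} and apply \eqref{two} to $H'/b$ on intervals starting at $0$. For all $t$,
\[
S_t/N\le b\int_0^tY(r)^2\,dr+C\int_0^tm(r)^2\,dr+O(N^{-2}).
\]
Both integrals increase with $t$, so $Y(t)^2\le2Y(0)^2+b\int_0^tY^2+C\int_0^tm^2$. Gronwall's lemma gives \eqref{P3}.
\end{proof}

\subsubsection*{Step 2}

Let $B_E$ be the set of real $\psi\in E$ with $\|\psi\|_{C^\alpha}\le1$, and let $a(t)=\sup_{\psi\in B_E}|\ip{\nu_t,\psi}|$.

\begin{proposition}\label{slave}
There are $\delta_1>0$ and $C$ such that, w.h.p., for every $t$ with $Y(t)\le\delta_1$,
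\[
Y(t)\le Ce^{2bt}\Big(Y(0)+\sup_{r\le t}e^{-2br}a(r)\Big).
\]
\end{proposition}

\begin{proof}
The constants $\tau$ and $\delta_1$ will be fixed at the end. Let $Z=\sup_{r\le t}e^{-2br}Y(r)$. By \eqref{P3},
\begin{equation}\label{Z}
Z\le2Y(0)+C_1\sup_{r\le t}e^{-2br}m(r).
\end{equation}
We have $m\le3Y$ by \eqref{P1}. With \eqref{P3} and Gronwall's lemma, this gives $m(r)\le C_\tau Y(0)$ for $r\le\tau$.

For $\tau\le r\le t$, apply \eqref{P2} to $e_j$ on $[r-\tau,r]$, and write $U_\tau e_j=U_\tau\Pi e_j+U_\tau(1-\Pi)e_j$. The first function belongs to $E$. To the second we apply \eqref{P1} and Proposition \ref{linear}(ii). We get
\[
m(r)\le C_\tau\,a(r-\tau)+C_2e^{b\tau}Y(r-\tau)+C_\tau\delta_1^\kappa\,Y(r).
\]
The constants $C_1$ and $C_2$ do not depend on $\tau$. Inserting these bounds in \eqref{Z},
\[
Z\le C'_\tau\Big(Y(0)+\sup_{r\le t}e^{-2br}a(r)\Big)+C_1\big(C_2e^{-b\tau}+C_\tau\delta_1^\kappa\big)Z .
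\]
Choose $\tau$ large and then $\delta_1$ small, so that the last coefficient is at most $\frac12$.
\end{proof}

We also note that, for every $\delta>0$, w.h.p.
\begin{equation}\label{net}
d_1(\mu_t,\rho)\le\delta/2+3Y(t)\qquad\text{for all }t.
\end{equation}
This follows from \eqref{P1}, applied to a finite $\delta/4$-net, for the uniform norm, in the set of $1$-Lipschitz functions that vanish at the origin.

We can now prove part (i) of the theorem. Let $\lambda=0$, so that $a=0$ for every $b>0$. We may assume $\varepsilon<\frac12$, and we take $b$ with $2bA<\varepsilon$. By Proposition \ref{slave} and continuity, w.h.p.\ $Y$ does not reach $\delta_1$ on $[0,A\log N]$, and $Y(A\log N)\le CN^{-1/2+2bA}\log N$. Both assertions follow from \eqref{P1} and \eqref{net}.

\subsubsection*{Step 3}

From now on $\lambda>0$. Define
\[
R=\sqrt N\,a(0),\qquad R_*=\sqrt N\sup_{\psi\in B_E}|\ip{\nu_0,V_0\psi}|,\qquad
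w(t)=\frac{g(t)}{\sqrt N}\Big(R_*+\frac R{1+t}\Big).
\]
By the central limit theorem, $R$ and $R_*$ converge in distribution. Since $U_t1=1$, the space $E$ contains no nonzero constant. As $V_0\ne0$, the limit of $R_*$ is almost surely positive. We may therefore assume $R_*\ge N^{-\kappa/4}$ and $R+R_*\le\log N$.

The operators $e^{tJ}$ are bounded uniformly in $t\in\R$, so \eqref{asym} gives
\begin{equation}\label{lin}
\frac{g(t)}{\sqrt N}\Big(cR_*-\frac{CR}{1+t}\Big)\le\sup_{\psi\in B_E}|\ip{\nu_0,U_t\psi}|\le Cw(t).
\end{equation}
Directly from the definition of $w$, for $r\le t$ and $-t_N\le s\le0$,
\begin{equation}\label{wprop}
w(r)\le(1+t-r)e^{-\lambda(t-r)}w(t),\qquad \sup_{r\le t_N+s}w(r)\le(R+R_*)e^{\lambda s}.
\end{equation}
Also $w(t_N+s)\ge R_*e^{\lambda s}$ for $s\ge0$. Hence, if $\hat t_\delta$ is the first time at which $w=\delta$, the sequence $\hat t_\delta-t_N$ is tight for every $\delta>0$.

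\begin{proposition}\label{boot}
There are $\delta_2>0$ and $C$ such that, w.h.p., for all $t\le\hat t_{\delta_2}$,
\begin{align}
Y(t)&\le C\big(w(t)+e^{\lambda t/2}Y(0)\big)\le C\big(w(t)+N^{-1/5}\big),\label{B1}\\
\sup_{\psi\in B_E}|\ip{\nu_t,\psi}-\ip{\nu_0,U_t\psi}|&\le C\big(w(t)^\kappa+N^{-\kappa/5}\big)w(t).\label{B2}
\end{align}
\end{proposition}

\begin{proof}
Take $\delta_2\le1$. For $t\le\hat t_{\delta_2}$ we have $e^{\lambda t}\le N^{1/2+\kappa/4}$, which gives the second inequality in \eqref{B1}.

For a constant $D>1$ to be chosen, let $t^*$ be the first time at which $Y(t)=D(w(t)+e^{\lambda t/2}Y(0))$. Let $t\le t^*\wedge\hat t_{\delta_2}$ and $\psi\in B_E$. Divide $[0,t]$ at the integers, $0=r_0<\dots<r_k=t$, and put $\psi_j=U_{t-r_j}\psi\in E$. Then
\[
\ip{\nu_t,\psi}-\ip{\nu_0,U_t\psi}=\sum_{j=1}^k\big(\ip{\nu_{r_j},\psi_j}-\ip{\nu_{r_{j-1}},U_{r_j-r_{j-1}}\psi_j}\big).
\]
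Apply \eqref{P2}, with $\tau=1$, to a basis of $E$. Using \eqref{wprop} and $(1+\kappa)/2<1$, we bound the sum by
\[
C\sum_jg(t-r_j)Y(r_j)^{1+\kappa}\le CD^{1+\kappa}\big(w(t)^{1+\kappa}+g(t)Y(0)^{1+\kappa}\big)
\le CD^{1+\kappa}\big(w(t)^\kappa+N^{-\kappa/5}\big)w(t).
\]
The last inequality uses $R_*\ge N^{-\kappa/4}$.

If $\delta_2$ is small in terms of $D$ and $N$ is large, this is at most $w(t)$, and $Y(t)\le\delta_1$. By \eqref{lin}, $a(t)\le Cw(t)$ with $C$ independent of $D$. Proposition \ref{slave}, \eqref{wprop} and $2b<\lambda/2$ now give
\[
Y(t)\le C_3\big(w(t)+e^{\lambda t/2}Y(0)\big),
\]
with $C_3\ge1$ independent of $D$. Choose $D=2C_3$. By continuity $t^*>\hat t_{\delta_2}$, and both estimates follow.
\end{proof}

It remains to prove part (ii) of the theorem. Given $\delta>0$, \eqref{net} and \eqref{B1} show that w.h.p.\ $T_\delta\ge\hat t_{\delta'}$, if $\delta'$ is small enough.

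For the upper bound, take $\delta_3\le\delta_2$ and $t=\hat t_{\delta_3}$. Then $R/((1+t)R_*)\to0$ in probability. By \eqref{lin} and \eqref{B2}, w.h.p.
\[
a(t)\ge c\delta_3-C\delta_3^{1+\kappa}\ge c\delta_3/2,
\]
once $\delta_3$ is fixed small enough. On the other hand $a(t)\le d_1(\mu_t,\rho)^\alpha$, by Jensen's inequality applied to an optimal coupling. With $\delta_0=(c\delta_3/2)^{1/\alpha}$, we conclude that w.h.p.\ $T_\delta\le\hat t_{\delta_3}$ for all $\delta\le\delta_0$. Since $\hat t_{\delta'}-t_N$ and $\hat t_{\delta_3}-t_N$ are tight, the theorem is proved.\qed

\subsection{Proof of Theorem \ref{gauss}}

Write $t=s_N$ and $\epsilon_N=g(t)/\sqrt N\to0$. W.h.p.\ $t<\hat t_{\delta_2}$. Moreover $e^{\lambda t/2}Y(0)=o(\epsilon_N)$, because $t\ge c\log N$.
Fix $\tau>0$. As in Step 2, w.h.p.
\[
|\ip{\nu_t,\varphi}-\ip{\nu_{t-\tau},U_\tau\Pi\varphi}|\le Ce^{b\tau}Y(t-\tau)+C_\tau Y(t)^{1+\kappa},
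\]
with $C$ independent of $\tau$. By \eqref{B1}, the right side is at most
\[
\epsilon_N\big(C(R+R_*)e^{-(\lambda-b)\tau}+o(1)\big),
\]
where $o(1)$ tends to zero in probability. By \eqref{B2} and \eqref{asym},
\[
\ip{\nu_{t-\tau},U_\tau\Pi\varphi}=\ip{\nu_0,U_t\Pi\varphi}+\epsilon_No(1)=g(t)\ip{\nu_0,V_t\varphi}+\epsilon_No(1).
\]
The second equality uses that the error term in \eqref{asym} takes values in $E$. Divide by $\epsilon_N$, and let first $N$ and then $\tau$ tend to infinity.\qed

\subsection{Proof of Corollary \ref{chaos}}

If $t_N-s_N\to\infty$, then $\mu_{s_N}\to\rho$ in probability by Theorem \ref{exit}. The first assertion follows because the vortices are exchangeable.

Let now $t=t_N-L$, and let $\psi_1,\dots,\psi_d$ be a real basis of $E$. By \eqref{B2}, \eqref{wprop} and \eqref{asym},
\[
e^{\lambda L}\ip{\nu_t,\psi_j}=\sqrt N\ip{\nu_0,V_t\psi_j}+r_j,
\]
where $r_j\to0$ in probability as first $N\to\infty$ and then $L\to\infty$.
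For every $t$ there is $j$ with $\operatorname{Var}_\rho(V_t\psi_j)\ge c$, and the central limit theorem is uniform on bounded subsets of $E$.
So, for some $c'>0$, all large $L$ and then all large $N$, each of the two events $\pm\ip{\nu_t,\psi_j}\ge c'e^{-\lambda L}$ has probability at least $\frac14$. By exchangeability,
\[
\operatorname{Cov}\big(\psi_j(x_1(t)),\psi_j(x_2(t))\big)=\operatorname{Var}\ip{\nu_t,\psi_j}+O(1/N)\ge c''e^{-2\lambda L}.
\]
The functions $\psi_j\otimes\psi_j$ are H\"older continuous, so this bounds the $d_1$-distance from below.\qed

\subsection{Proof of Theorem \ref{critical}}

We first list the properties of the limit points. We then show that, for shear flows, these properties determine the limit.

\subsubsection*{Step 1}

Tightness follows from \eqref{holder}. Pass to a subsequence on which $V_{t_N}\to V$ and the pair $\big((\mu_{t_N+s})_s,\sqrt N\nu_0|_E\big)$ converges in distribution to $(\omega,\cW|_E)$. Define $\zeta$ by $\ip{\zeta,\varphi}=\cW(V\varphi)$. Since $\mathcal N^{p+1}=0$, the range of the adjoint of $V$ is spanned by combinations of eigenfunctions, and $\zeta\in\cZ$. Almost surely the following hold.
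\begin{enumerate}
\item[(a)] For every $s$, $\omega_s$ has a density and $\int\omega_s\log\omega_s\le\int\rho\log\rho$.
\item[(b)] $\omega$ is a weak solution of \eqref{euler}.
\item[(c)] As $s\to-\infty$, we have $\ip{\rho-\omega_s,\log\rho}=O(e^{2\lambda s})$ and $\|\omega_s-\rho\|_{L^1}=O(e^{\lambda s})$. Moreover
$\ip{\omega_s-\rho-e^{s\cL}\zeta,\psi}=O(e^{(1+\kappa)\lambda s})$ for $\psi\in E$.
\end{enumerate}

For (a), let $f$ be continuous. Formula \eqref{liouville} with $F=\prod_ie^{f(x_i)}/\rho(x_i)$ reads
\[
\EE\exp\big(N\ip{\mu_t,f}-N\ip{\mu_0,\log\rho}\big)=\Big(\int e^f\Big)^N.
\]
By Markov's inequality, $\ip{\omega_s,f}-\log\int e^f\le\int\rho\log\rho$ almost surely. By continuity this holds for all $s$ and $f$ simultaneously, and the variational formula for the entropy gives (a).

By (a), the diagonal is negligible for $\omega_s\otimes\omega_s$. We can therefore pass to the limit in \eqref{weak}, which gives (b).

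For (c), use \eqref{wprop} to apply Proposition \ref{boot} at the times $t_N+s$ with $s\le0$ and $(R+R_*)e^{\lambda s}<\delta_2$. The limit of $S_{t_N+s}/N$ is $\ip{\rho-\omega_s,\log\rho}$, which is thus at most $C(R+R_*)^2e^{2\lambda s}$. By (a), it is at least the relative entropy $\int\omega_s\log(\omega_s/\rho)$, so Pinsker's inequality gives the $L^1$ bound. The last estimate follows from \eqref{B2}, because \eqref{asym} gives
\[
\ip{\nu_0,U_{t_N}U_s\psi}\longrightarrow\cW(VU_s\psi)=\ip{e^{s\cL}\zeta,\psi}.
\]
This proves part (i).

\subsubsection*{Step 2}

Let $\rho$ be a shear flow and $\zeta\in\cZ$. Lemma \ref{exist} provides a solution $\omega^\zeta$ that satisfies \eqref{ancient}.
We claim that every $\omega$ with the properties (a)--(c) equals $\omega^\zeta$.
This proves part (ii): it identifies all limit points, and it gives uniqueness, since every solution satisfying \eqref{ancient} has these three properties. In this step, constants may depend on $\omega$ and $\zeta$.

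The function $\omega^\zeta$ is transported by a measure-preserving flow and tends to $\rho$ as $s\to-\infty$. So it has the same mass, entropy, minimum and maximum as $\rho$. Put
\[
h=\omega-\omega^\zeta,\qquad \Sigma(s)=-\ip{h_s,\log\omega^\zeta_s}=\int\rho\log\rho-\int\omega_s\log\omega^\zeta_s .
\]
By (a), $\Sigma\ge\int\omega\log(\omega/\omega^\zeta)$. Write $h=h'+h''$, with $h''=h\mathbf 1_{\{\omega>2\omega^\zeta\}}$. The function $z\log z-z+1$ is at least $c(z-1)^2$ on $[0,2]$ and at least $c(z-1)$ on $[2,\infty)$. Together with Pinsker's inequality, this gives
\begin{equation}\label{ckp}
\|h\|_{L^1}^2+\|h'\|_{L^2}^2+\|h''\|_{L^1}\le C\Sigma .
\end{equation}
Moreover,
\[
\Sigma=\ip{\rho-\omega,\log\rho}-\int\omega^\zeta\log(\omega^\zeta/\rho)-\ip{h,\log(\omega^\zeta/\rho)},
\]
so $\Sigma(s)=O(e^{2\lambda s})$ as $s\to-\infty$. The computation that led to \eqref{Sdot}, now with the transported function $\log\omega^\zeta$, gives
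\[
\dot\Sigma=-\iint H_{\log\omega^\zeta}\,dh\,dh .
\]
In particular $|\dot\Sigma|\le C\Sigma$ on bounded intervals. It is therefore enough to prove that $\Sigma$ vanishes near $-\infty$.

Use the decomposition \eqref{split} with a new value of $\sigma$, and let $\tilde m(s)=\max_j|\ip{h_s,e_j}|$. By \eqref{ckp},
\[
\Big|\iint H'\,dh\,dh\Big|\le C\sigma\|h'\|_{L^2}\|h\|_{L^1}+M_0\|h''\|_{L^1}^2\le C\sigma\Sigma+C\Sigma^2,
\]
with $C$ independent of $\sigma$. The kernel $H_{\log\omega^\zeta}-H_{\log\rho}$ is $O(e^{\lambda s})$. So, if $\sigma$ is small, $\dot\Sigma\le\lambda\Sigma+C\tilde m^2$ near $-\infty$, and there
\begin{equation}\label{Sig}
\Sigma(s)\le C\int_{-\infty}^se^{\lambda(s-r)}\tilde m(r)^2\,dr .
\end{equation}

Formula \eqref{duhamel} holds for both $\omega-\rho$ and $\omega^\zeta-\rho$. Subtracting, for $r_0<s$,
\[
\ip{h_s,e_j}=\ip{h_{r_0},U_{s-r_0}e_j}+\int_{r_0}^s\iint H_{U_{s-r}e_j}\,dh_r\,d(\omega_r+\omega^\zeta_r-2\rho)\,dr .
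\]
Split $e_j=\Pi e_j+(1-\Pi)e_j$. By (c) and \eqref{ancient}, the first term on the right is
$O\big(g(s-r_0)e^{(1+\kappa)\lambda r_0}+e^{b(s-r_0)}e^{\lambda r_0}\big)$, which vanishes as $r_0\to-\infty$.
By Proposition \ref{linear}(iii), $\|U_te_j\|_{C^2}\le Cg(t)$.
Let $D(s)=\sup_{r\le s}e^{-\lambda r}\Sigma(r)^{1/2}$, which is finite. Then
\[
\tilde m(s)\le C\int_{-\infty}^sg(s-r)\,e^{\lambda r}\,\Sigma(r)^{1/2}\,dr\le Ce^{2\lambda s}D(s).
\]
With \eqref{Sig}, this gives $D(s)\le Ce^{\lambda s}D(s)$. Hence $D(s)=0$ for $s$ near $-\infty$.\qed

\subsection{Proof of Corollary \ref{gumbel}}

The operator $\cL$ commutes with horizontal translations and vanishes on functions of $x_2$ alone. Under the hypothesis, $p=0$ and $\cZ=\{\operatorname{Re}(\xi\zeta_0):\xi\in\mathbb C\}$, where $\zeta_0=e^{2\pi ikx_1}f(x_2)$ is an eigenfunction with $k\ne0$.

The law of $\zeta$ in Theorem \ref{critical} is Gaussian, nonzero and invariant under horizontal translations. So the corresponding $\xi$ is a circular complex Gaussian variable. Changing the subsequence only multiplies $\xi$ by a phase, so the whole sequence converges.

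Normalize $f$ so that $\EE|\xi|^2=1$. Then $\Gamma=-\log|\xi|^2$ is a standard Gumbel variable, independent of the uniform angle $\arg\xi$. Let $\omega^*=\omega^{\operatorname{Re}\zeta_0}$. By uniqueness, $\omega^\zeta$ is obtained from $\omega^*$ by the time shift $\lambda^{-1}\log|\xi|=-\Gamma/(2\lambda)$ and a horizontal translation. Given $\Gamma$, this translation is uniform modulo $1/k$. By uniqueness again, $1/k$ is a horizontal period of $\omega^*$.\qed

\subsection{Proof of Proposition \ref{linear}}

Let $X_t$ be the flow of $u$, and let $B\varphi=K*(\varphi\nabla\rho)$. The operator $B$ is bounded from $L^2$ to $H^1$, and from $C^k$ to $C^{k+3/4}$ for $k\ge0$. The equation
\begin{equation}\label{mild}
U_t\varphi=\varphi\circ X_t+\int_0^t(BU_s\varphi)\circ X_{t-s}\,ds
\end{equation}
is solved by iteration in each of the spaces of the statement. It also shows that, in each of them, $U_1$ is a compact perturbation of $\varphi\mapsto\varphi\circ X_1$.
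The latter operator has spectral radius $1$ on $L^2$, and at most $e^{\alpha\|\nabla u\|_\infty}$ on $C^\alpha$. By the analytic Fredholm theorem, the spectrum of $U_1$ outside the corresponding closed disc consists of isolated eigenvalues of finite multiplicity.

Take $b>0$ such that the circle $|z|=e^b$ avoids the spectrum on $L^2$, and $\alpha\le\frac12$ with $\alpha\|\nabla u\|_\infty<b$. An eigenfunction in $C^\alpha$ belongs to $L^2$, so the circle also avoids the spectrum on $C^\alpha$. The formula
\[
\Pi=1-\frac1{2\pi i}\oint_{|z|=e^b}(z-U_1)^{-1}\,dz
\]
defines a real projection of finite rank on both spaces, and the two definitions agree on $C^\alpha$. Since $C^\alpha$ is dense in $L^2$, the two ranges coincide. On this range $U_t$ is a matrix group, which gives (i). On the kernel of $\Pi$ the spectral radius of $U_1$ is less than $e^b$, which gives (ii).

For a shear flow, $\|\varphi\circ X_t\|_{C^k}\le C_k(1+|t|)^k\|\varphi\|_{C^k}$. The same argument then applies on every $C^k$, both to $U_t$ and to $e^{t\cL}$. This gives (iii).\qed

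\section{Appendix}

Part (ii) of the first lemma is a variant of the large deviation estimate of \cite{JW18}. It allows a large kernel, provided that its sections are small in $L^2$. The proof uses the standard decoupling argument \cite{dG99}.

\begin{lemma}\label{moment}
Let $x_1,\dots,x_N$ be independent with law $\rho$, and let $\nu=N^{-1}\sum_i\delta_{x_i}-\rho$.
\begin{enumerate}
\item[(i)] If $\|\psi\|_\infty\le1$, then $\EE\exp\big(N\ip{\nu,\psi}^2/4\big)\le2$.
\item[(ii)] Let $H$ be a symmetric measurable kernel with $|H|\le M$ and $\sup_y\|H(\cdot,y)\|_{L^2(\rho)}\le e^{-8M}/16$. Then
\[
\EE\exp\Big(N\Big|\iint H\,d\nu\,d\nu\Big|\Big)\le6e^{4M}.
\]
The hypothesis holds, with $M=\frac1{40}$, for every symmetric kernel bounded by $\frac1{40}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Hoeffding's lemma, $\EE\exp(z\sqrt N\ip{\nu,\psi})\le e^{z^2/2}$. Averaging over a centered Gaussian $z$ of variance $\frac12$ gives (i).

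For (ii), put $\sigma=e^{-8M}/16$, $q(x)=\int H(x,y)\rho(y)\,dy$ and $\bar H(x,y)=H(x,y)-q(x)-q(y)+\int q\rho$. This kernel has mean zero in each variable, $|\bar H|\le4M$, and $\|\bar H(\cdot,y)\|_{L^2(\rho)}\le2\sigma$. We have
\[
N\iint H\,d\nu\,d\nu=\frac1N\sum_{i,j}\bar H(x_i,x_j),
\]
and the terms with $i=j$ contribute at most $4M$ in absolute value.

The remaining sum $F$ is the average, over all $I\subset\{1,\dots,N\}$, of $4\sum_{i\in I}f_I(x_i)$, where $f_I=N^{-1}\sum_{j\notin I}\bar H(\cdot,x_j)$. The function $f_I$ has mean zero and is bounded by $4M$. Apply Jensen's inequality, and integrate in the variables $x_i$, $i\in I$, using $e^z\le1+z+\frac12z^2e^{|z|}$. We obtain
\[
\EE e^{\pm F}\le\max_I\EE\exp\big(8e^{16M}N\|f_I\|_{L^2(\rho)}^2\big).
\]
By orthogonality, $\EE\|f_I\|_{L^2(\rho)}\le2\sigma/\sqrt N$. Changing one $x_j$ changes this norm by at most $4\sigma/N$. By the bounded differences inequality, $\sqrt N\|f_I\|_{L^2(\rho)}\le2\sigma(1+\xi)$, where $\xi\ge0$ and $\PP(\xi>s)\le e^{-s^2/2}$. The last exponent is thus at most $(1+\xi^2)/4$, and $\EE e^{\pm F}\le2e^{1/4}\le3$.
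\end{proof}

The second lemma follows the scheme of \cite{BGS02}; see \cite{LZ13} for unstable manifolds in general.

\begin{lemma}\label{exist}
Let $\rho$ be a shear flow with $\lambda>0$, and let $\zeta\in\cZ$. There is a solution $\omega^\zeta\in C(\R;C^2)$ of \eqref{euler} that satisfies \eqref{ancient}.
\end{lemma}

\begin{proof}
We use the classical fact that \eqref{euler} is globally well posed for vorticity in $C^{k+\gamma}$, $k\ge0$, $0<\gamma<1$ \cite{MB02}.
The function $\zeta$ is smooth, and $\|e^{s\cL}\zeta\|_{C^3}\le Ce^{\lambda s}$ for all $s$. Let $\rho+f$ be the smooth solution with $f_{-n}=e^{-n\cL}\zeta$, and let $v=K*f$. Then
\[
\partial_sf+(u+v)\cdot\nabla f=-v\cdot\nabla\rho .
\]
Consider the norm $\|f\|_*=\sum_{|\beta|\le3}\varepsilon^{\beta_2}\|\partial^\beta f\|_\infty$, with $\varepsilon\le1$.
Since $u\cdot\nabla=u_1(x_2)\partial_1$, each term of the commutator $[\partial^\beta,u\cdot\nabla]f$ has at most $|\beta|$ derivatives on $f$, fewer than $\beta_2$ of which are vertical.
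Integrating along characteristics, we find that, while $\|f\|_*\le1$, the norm $\|f\|_*$ grows at rate at most $C\varepsilon\|f\|_*+C_\varepsilon\|v\|_{C^3}$.
By interpolation, $\|v\|_{C^3}\le\eta\|f\|_{C^3}+C_\eta\|f\|_{L^2}$ for every $\eta>0$. Choosing $\varepsilon$ and then $\eta$ small,
\[
\|f_s\|_*\le e^{\lambda(s+n)/2}\|f_{-n}\|_*+C\int_{-n}^se^{\lambda(s-r)/2}\|f_r\|_{L^2}\,dr .
\]
Duhamel's formula for $\partial_sf=\cL f-v\cdot\nabla f$ gives
\[
\|f_s-e^{s\cL}\zeta\|_{L^2}\le C\int_{-n}^sg(s-r)\|f_r\|_*^2\,dr .
\]
Hence $F(s)=\sup_{-n\le r\le s}e^{-\lambda r}\|f_r\|_*$ satisfies $F(s)\le C+Ce^{\lambda s}F(s)^2$, and $F(-n)\le C$. By continuity, $F\le2C$ on $[-n,s_0]$, for some $s_0$ independent of $n$.

By the Arzel\`a--Ascoli theorem, a subsequence of these solutions converges in $C^2$, locally uniformly on $(-\infty,s_0]$, as $n\to\infty$. The limit is a solution that satisfies \eqref{ancient}. Its value at $s_0$ belongs to $C^{2+\gamma}$, so it extends to all times.
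\end{proof}

\end{document}
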